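\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,a4wide}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{propos}[thm]{Proposition}
\def\R{{\mathbb R}}\def\P{{\mathbb P}}\def\E{{\mathbb E}}
\def\cX{{\mathcal X}}\def\vep{\varepsilon}\def\had{\textsc{had}}
\def\bl{\bar\lambda}
\newcommand{\head}[1]{\medskip\noindent{\bf #1.}\ }

\begin{document}

\centerline{\Large Uniform local equilibrium and all invariant measures}
\centerline{\Large of the multiclass Hammersley-Aldous-Diaconis process}

\vskip1truecm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\bf Abstract:}
Ferrari and Martin used queues in tandem to build invariant measures for the multiclass Hammersley-Aldous-Diaconis process, and proved uniqueness among spatially ergodic measures. We show that mixtures of their measures attract every initial configuration, at a uniform rate. In a window of length $\ell$, on events with at most $\ell\log t$ particles per line, the law at time $t$ is within $O(\ell t^{-1/3}(\log t)^{14})$ of such a mixture. Shocks are allowed. The bound is optimal up to the power of the logarithm, and that power cannot be less than $1/3$. It follows that these mixtures are the only invariant measures, in any moving frame, with no assumption of translation invariance or of the existence of densities. We also find exactly which configurations are attracted to each queueing measure.

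\head{AMS Classification} 60K35, 60K25, 82C22

\section{The coupled Hammersley-Aldous-Diaconis process}

Let $\cX$ be the set of locally finite $\eta\subset\R$ such that $|\eta\cap[0,y]|/\sqrt y\to\infty$ as $y\to\infty$. Let $\omega$ be a Poisson process of rate 1 in $\R\times\R^+$. In the \emph{Hammersley-Aldous-Diaconis (\had) process} governed by $\omega$, each point $(x,t)\in\omega$ moves to $x$ the closest particle on its left, or creates a particle at $x$ if there is none. The construction \cite{AD,Sep} is recalled in Section \ref{s2}. Homogeneous Poisson processes are invariant.

The \emph{coupled process} $\eta_t=(\eta^1_t,\dots,\eta^n_t)\in\cX^n$ consists of $n$ \had{} processes, called lines, governed by the same $\omega$. If $\eta^1\subset\dots\subset\eta^n$, the differences $\eta_t^i\setminus\eta_t^{i-1}$ form the \emph{multiclass process}. We work with the coupled process and do not require the lines to be ordered.

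\head{Invariant measures}
Take independent Poisson processes $\alpha^1,\dots,\alpha^n$ with rates $0<\rho^1<\dots<\rho^n$. Feed $\alpha^i$ into a series of stationary queues whose potential service times are $\alpha^{i+1},\dots,\alpha^n$, and call the final departure process $\eta^i$; in particular $\eta^n=\alpha^n$. Let $\pi_\rho$ be the law of $(\eta^1,\dots,\eta^n)$. Its $i$th marginal is Poisson of rate $\rho^i$. The main theorem of Ferrari and Martin \cite[Theorem 1]{FM} says that $\pi_\rho$ is invariant for the coupled process. They also prove that it attracts the spatially ergodic laws with densities $\rho$, and so is the only invariant law among them.

For general $\rho\in[0,\infty)^n$, apply the construction to the distinct positive values of $\rho$. Make lines of equal density identical and lines of density zero empty. For a probability measure $m$ on $[0,\infty)^n$ put $\pi_m=\int\pi_\rho\,m(d\rho)$.

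\begin{thm}\label{t1}
For a probability measure $\mu$ on $\cX^n$ the following are equivalent.
\begin{itemize}
\item[(i)] $\mu$ is invariant for the coupled process.
\item[(ii)] For some $v\in\R$, $\mu$ is invariant for the process seen from a frame moving at velocity $v$.
\item[(iii)] For arbitrarily large $t$, $\mu$ is the law at time $t$ of the process with some initial law.
\item[(iv)] $\mu=\pi_m$ for a probability measure $m$ on $(0,\infty)^n$.
\end{itemize}
Moreover, let $t_j\to\infty$ and let $\mu_j$ be the law at time $t_j$ of a coupled process with an arbitrary initial law, which may depend on $j$. If $\mu_j$ converges weakly, as a law on $n$-tuples of locally finite measures, then the limit is $\pi_m$ for some $m$ on $[0,\infty)^n$.
\end{thm}

Thus the extremal invariant measures of the multiclass process are exactly those given by $\pi_\rho$ with $0<\rho^1\le\dots\le\rho^n$. No frame has a stationary shock.

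\head{Domains of attraction}
Convergence to $\pi_\rho$ is decided by the densities to the right of the origin.

\begin{thm}\label{t2}
Let $\eta\in\cX^n$ and $\rho\in(0,\infty)^n$. The coupled process started from $\eta$ converges weakly to $\pi_\rho$ if and only if
\[
\lim_{y\to\infty}|\eta^i\cap(0,y]|/y=\rho^i,\qquad i=1,\dots,n.
\]
In that case it converges in total variation on every bounded interval.
\end{thm}

\head{Uniform local equilibrium}
Both theorems come from one estimate, which is our main result. Let $W=(0,\ell]$. Call an event \emph{admissible} if it depends only on the particles in $W$ and implies that each line has at most $\ell\log t$ particles there. Set
\[
d_{\ell,t}(\mu,\mu')=\sup\{|\mu(A)-\mu'(A)|:\ A\hbox{ admissible}\}.
\]
Some cap on the number of particles is needed for a uniform statement, since most particles of a sufficiently fine lattice have not moved by time $t$.

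\begin{thm}\label{t3}
There is an absolute constant $C$ such that for all $n\ge1$, $t\ge2$, $\ell\ge1$ and $\eta\in\cX^n$ there is a probability measure $m$ on $(0,\infty)^n$ with
\[
d_{\ell,t}({\rm Law}(\eta_t),\pi_m)\le C\,n^2\,\ell\,t^{-1/3}(\log t)^{14}.
\]
\end{thm}

By translating $\eta$, the window can be placed anywhere, for instance on a shock.

\head{Shocks}
A shock between two flat profiles fluctuates on the scale $t^{1/3}$. This suggests that the right bound is $C\ell t^{-1/3}$. That bound is false, even for one line of bounded density.

\begin{thm}\label{t4}
There is $c>0$ such that for all large $t$ and $1\le\ell\le t^{1/3}(\log t)^{-1/3}$, some $\eta\in\cX$ satisfies
\[
\inf_m d_{\ell,t}({\rm Law}(\eta_t),\pi_m)\ge c\,\ell\,t^{-1/3}(\log t)^{1/3}.
\]
Outside an event of probability $O(t^{-3})$, the configuration $\eta_t\cap W$ in this example is contained in a Poisson process of rate $2$.
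\end{thm}

So $1/3$ is the exact exponent both for the uniform rate of convergence and for the length of the windows on which local equilibrium holds uniformly. We do not determine the power of the logarithm, which lies between $1/3$ and $14$.

The measure $m$ in Theorem \ref{t3} is the law of the directions of the backward characteristics through the window. The difficulty is that these directions are random and depend on the same points as the configuration in the window. In Section \ref{s4} we decouple the two by resampling $\omega$ one scale at a time. At scale $r$, resampling changes a direction with probability about $(r/t)^{1/3}$ (Proposition \ref{p8}), while the points at that scale affect the window with probability about $\ell r^{-1/3}$. The product is $\ell t^{-1/3}$ at every scale.

\head{Related work}
Cator and Pimentel \cite{CP1} recovered the \had{} equilibria from Busemann functions and proved uniqueness under spatial ergodicity, also for random weights. Methods of this type give convergence when asymptotic slopes are assumed \cite{CP1,BCK}, so the new part of Theorem \ref{t2} is the necessity. For asymmetric exclusion, Liggett \cite{Lig} classified the invariant measures, and Bahadoran and Mountford \cite{BM} proved convergence from configurations having a density. Andjel, Bramson and Liggett \cite{ABL} found a mixture at a shock with product initial law.

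The closest results to Theorem \ref{t1} are the classifications for the KPZ equation \cite{JRS,DS1}, for the KPZ fixed point \cite{DS2}, and for half-space geometric last passage percolation \cite{DSY}; the last includes jointly invariant measures. These proofs first show that an extremal invariant measure has asymptotic slopes, and on the full line they then exclude stationary shocks. They give no rate that is uniform in the initial condition. The closest results to Theorem \ref{t3} are the local stationarity theorems \cite{BBS,BF}. They reach windows of length $o(t^{2/3})$, but concern a characteristic of known, deterministic direction. We know of no earlier estimate uniform over all initial configurations.

Several tools are borrowed. The comparison with stationary processes in Section \ref{s2} follows \cite{CG,CP2}. Section \ref{s3} uses the Gibbs property of the line ensemble of \cite{PS}, in the spirit of \cite{CH} and of the twin peaks estimates in \cite{CHH,CHHM}. The asymptotic independence of different directions used in Section \ref{s6} is the mechanism behind the $t^{1/3}$ shock fluctuations of \cite{FN,FGN}.

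\section{Last passage representation}\label{s2}

Throughout, $t$ is large, $\ell\ge 1$, and
\[
\sigma=(\log t)^2,\qquad \delta=t^{-1/3}.
\]
The constants $C,c$ are absolute. An event holds \emph{with high probability} (w.h.p.) if its complement has probability $O(t^{-A})$ for every $A$, uniformly in the other parameters. Polynomially many such events hold simultaneously w.h.p.

We label a point of $\omega$ by its position and its \emph{depth}, which is $t$ minus its time. A \emph{chain} is a sequence of points increasing in both position and depth. For $q=(y,s)$ and $x\le y$, let $L(x;q)=L(x;y,s)$ be the maximal length of a chain in $(x,y]\times[0,s]$. The \emph{size} and \emph{slope} of $q$ are
\[
r(q)=\sqrt{ys},\qquad\lambda(q)=\sqrt{s/y}.
\]

Suppose a line has configuration $\eta$ at time $t-s$. Let $N$ be its counting function, so that $N(0)=0$ and $N(b)-N(a)=|\eta\cap(a,b]|$. Put
\begin{equation}\label{var}
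F_x(y)=L(x;y,s)-N(y),\qquad h(x)=\max_{y\ge x}F_x(y).
\end{equation}
Then at time $t$ the line has $h(a)-h(b)$ particles in $(a,b]$ \cite{AD,Sep}. This formula defines the process on all of $\cX$. Let $Z(x)$ be the smallest maximizer in \eqref{var}.

Exchanging the tails of two crossing paths gives the standard inequality
\begin{equation}\label{quad}
L(a;y',s')-L(b;y',s')\le L(a;y,s)-L(b;y,s),\qquad a\le b\le y\le y',\quad s'\le s.
\end{equation}
For $q=(y,s)$ with $y\ge\ell$, let $\Phi(q)\subset W$ be the configuration with $L(a;q)-L(b;q)$ particles in each $(a,b]\subset W$. By \eqref{quad}, $\Phi(y,s)$ decreases in $y$ and increases in $s$.

\begin{lemma}\label{l5}
$Z$ is nondecreasing. Let $y\ge\ell$. If $Z(0)\ge y$ then $\eta_t\cap W\subset\Phi(y,s)$. If $Z(\ell)\le y$ then $\eta_t\cap W\supset\Phi(y,s)$.
\end{lemma}

\head{Proof}
If $a<b$ and $Z(b)<Z(a)$, then by \eqref{quad} $Z(b)$ also maximizes $F_a$, which is a contradiction. Now let $0\le a<b\le\ell$. If $Z(0)\ge y$, take $z=Z(a)\ge y$ and note that $h(a)-h(b)\le L(a;z,s)-L(b;z,s)$. If $Z(\ell)\le y$, take $z=Z(b)\le y$ and note the reverse inequality. In both cases conclude with \eqref{quad}. \qed

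\medskip
We use the following tail bound \cite{BDJ,LM,LMR}; see also \cite[Section 1.2.2]{BSS}. If $L$ is the maximal length of a chain in a rectangle of area $r^2\ge1$, then
\begin{equation}\label{tail}
\P(|L-2r|\ge ur^{1/3})\le Ce^{-cu^{3/2}},\qquad 0\le u\le r^{2/3}.
\end{equation}
Together with the first moment bound $\P(L\ge k)\le(er/k)^{2k}$, this gives
\begin{equation}\label{tail2}
\P(|L-2r|\ge u(1+r)^{1/3})\le Ce^{-cu},\qquad u,r\ge0 .
\end{equation}
A union bound over a grid and the monotonicity of $L$ yield two uniform versions. For fixed $x$ and $s$, w.h.p.
\begin{equation}\label{u1}
|L(x;y,s)-2r|\le C(1+r)^{1/3}\log^2(t+r)\quad\hbox{for all }y\ge x,\hbox{ where }r=\sqrt{(y-x)s}.
\end{equation}
Also, w.h.p.
\begin{equation}\label{u2}
|L(0;p)-2r(p)|\le C\sigma(1+r(p))^{1/3}\quad\hbox{for all }p\in[0,t^3]\times[0,t].
\end{equation}

Write $\Psi_r(\lambda)=\Phi(r/\lambda,r\lambda)$ for the configuration determined by the point of size $r$ and slope $\lambda$, and put $\Psi_r(0)=\emptyset$. It increases with $\lambda$.

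\begin{lemma}\label{l6}
If $r\ge1$ and $0\le\lambda\le\lambda'\le r/(2\ell)$, then $\P(\Psi_r(\lambda)\ne\Psi_r(\lambda'))\le C\ell(\lambda'-\lambda)$.
\end{lemma}

\head{Proof}
Let $f(a)$ be the mean of $L$ for a rectangle of area $a$. It is continuous, and concave by \eqref{quad}. So its slope on $[r^2/2,\infty)$ is at most $2f(r^2/2)/r^2\le C/r$. The probability in question is at most
\[
\E|\Psi_r(\lambda')|-\E|\Psi_r(\lambda)|=f(r^2-\ell r\lambda)-f(r^2-\ell r\lambda')\le C\ell(\lambda'-\lambda).\qed
\]

\begin{lemma}\label{l7}
Let $q=(y,s)$ and $\vep$ satisfy
\[
s\le t,\qquad\sigma^6\le r(q)\le t^3,\qquad\sigma r(q)^{-1/3}\le\vep\le1,\qquad\ell\le\vep y/2.
\]
Let $\zeta^\pm$ be the configurations at time $t$ of processes governed by $\omega$ and started from Poisson processes of rates $\lambda(q)e^{\pm\vep}$, independent of $\omega$. Then w.h.p.
\[
\zeta^-\cap W\subset\Phi(q)\subset\zeta^+\cap W.
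\]
If $q'$ satisfies the same hypotheses and $\lambda(q')=\lambda(q)e^{2\vep}$, then $\Phi(q)\subset\Phi(q')$ w.h.p.
\end{lemma}

\head{Proof}
Fix a sign. Let $\lambda=\lambda(q)e^{\pm\vep}$ and $r=s/\lambda=r(q)e^{\mp\vep}$. The configuration at time $t-s$ is Poisson of rate $\lambda$ and independent of the points of smaller depth; use it in \eqref{var}. For $x\in\{0,\ell\}$ and $u\ge0$ put $z_u=x+u^2s/\lambda^2$. We apply \eqref{u1} and its analogue for Poisson counts, which has exponent $1/2$. W.h.p., for all $u\ge0$,
\[
F_x(z_u)-F_x(z_1)\le-r(u-1)^2+C\log^2(t+r(1+u))\Bigl((r(1+u))^{1/3}+(r|u^2-1|)^{1/2}\Bigr).
\]
Since $r\ge\sigma^6/e$, the right side is negative for $u\ge2$. For $u\le2$ the squared logarithm is at most $C\sigma$. As $\vep\ge c\sigma r^{-1/3}$, the right side is then negative whenever $|u-1|\ge\vep/8$.

For $\zeta^-$ this gives $Z(0)\ge(1-\vep/8)^2e^{2\vep}y\ge y$. For $\zeta^+$ it gives $Z(\ell)\le\ell+(1+\vep/8)^2e^{-2\vep}y\le y$. Now apply Lemma \ref{l5}. For the last claim, insert a stationary process of density $\lambda(q)e^\vep$ between $\Phi(q)$ and $\Phi(q')$. \qed

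\section{Near maximizers}\label{s3}

Fix a deterministic $\eta\in\cX$ and let $F=F_0$ be given by \eqref{var} with $s=t$. Define
\[
y_j=t\sigma^{-2}e^{j\delta},\qquad I_j=[y_j,y_{j+1}),\qquad I_j^+=I_{j-1}\cup I_j\cup I_{j+1},
\]
\[
S(g)=\{y\ge0:F(y)\ge\max F-g\}.
\]
Call an index $j\ge0$ \emph{contested} if $S(g)$ meets both $I_j$ and the complement of $I_j^+$. Let $X(g)$ be the number of contested indices.

\begin{propos}\label{p8}
For every $\eta\in\cX$ and $1\le g\le t^{1/3}/(4\sigma^2)$ we have $\E X(g)\le C\sigma^2g\delta$.
\end{propos}

\head{Proof}
Let $T$ be the set of jumps of $y\mapsto L(0;y,t)$, so that $F(y)=|T\cap(0,y]|-N(y)$. We shall move points of $T$ so that a contested block becomes the clear winner.

\emph{The law of $T$.} Fix $Y>0$. List the points of $\omega$ in $(0,Y]\times[0,t]$ by increasing position $x_1<x_2<\cdots$. Given their number, their depths are ordered according to a uniform permutation independent of the positions. Apply the Robinson--Schensted correspondence to this permutation, and replace each entry $i$ of the recording tableau by $x_i$. By Schensted's theorem \cite{Sch}, the first row is $T\cap(0,Y]$.

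Given its shape, the recording tableau is uniform. Hence the real tableau is uniform among the fillings of that shape by numbers in $(0,Y]$ that increase along rows and columns. Condition on the shape and on all rows but the first. Then $T\cap(0,Y]$ is uniform among the sets of the given cardinality whose $i$th point is smaller than the $i$th entry of the second row, whenever that entry exists. This constraint is preserved when points move to the left.

\emph{Raising a block.} Fix $j\ge0$ and an integer $k\le K:=t^{1/3}/\sigma^2$. Put $a=|T\cap I_{j-1}|$, $b=|T\cap I_{j+1}|$ and $r=\sqrt{ty_j}\ge t/\sigma$. Let $E_j$ be the event that $a$ and $b$ both lie within $C\sigma^2\delta\cdot r\delta$ of $r\delta$. Since $r^{1/3}\log^2(t+r)\le\sigma^2r\delta^2$, applying \eqref{tail2} at $y_{j-1},\dots,y_{j+2}$ gives $\P(E_j^c)\le Ce^{-c\log^2(t+r)}$. Therefore
\[
\sum_{j\ge0}\P(E_j^c)\le\delta.
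\]

On $E_j$, form $T'$ by deleting $k$ uniformly chosen points of $T\cap I_{j+1}$ and inserting $k$ independent uniform points in $I_{j-1}$. Take $Y\ge y_{j+2}$ and condition as above. To compute the density of $T'$, sum over the $\binom{a+k}k$ choices of inserted points and integrate over the deleted positions. The constraint holds for $T'$ whenever it holds for $T$. So the law of $T'$ on $E_j$ has density, with respect to the law of $T$, at most
\[
\Bigl(\frac{|I_{j+1}|}{|I_{j-1}|}\Bigr)^k\binom{a+k}k\Big/\binom bk\le\Bigl(e^{2\delta}\,\frac{a+k}{b-k}\Bigr)^k\le(1+C\sigma^2\delta)^K\le C.
\]
Here $|I_{j\pm1}|$ denotes length, and we used $k\le r\delta^2$. The bound does not depend on $Y$. Hence for all measurable $A$,
\begin{equation}\label{raise}
\P(E_j,\ T'\in A)\le C\,\P(T\in A).
\end{equation}

\emph{Counting.} Let $D_j(T)$ be the maximum of $F$ on $I_j^+$ minus its maximum on $[0,\infty)\setminus I_j^+$. Passing from $T$ to $T'$ raises $F$ by $k$ on $I_j$, raises it by an amount in $[0,k]$ on the rest of $I_j^+$, and leaves it unchanged elsewhere. So if $j$ is contested then $|D_j(T')-k|\le g$. By \eqref{raise},
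\[
\P(j\hbox{ contested},\ E_j)\le C\,\P(|D_j(T)-k|\le g).
\]
Average over the integers $k\in(g,K]$, of which there are at least $K/2$. The left side is then at most $C(g/K)\P(D_j(T)>0)$. Since $D_j(T)>0$ for at most three indices, summing over $j$ gives $\E X(g)\le Cg/K+\delta$. \qed

\medskip
Define the truncated slope
\[
\bl(y)=\min\bigl\{\sigma,\max\{1/t,\sqrt{t/y}\}\bigr\}.
\]
Call an interval \emph{short} if it is contained in $[1/t,\sigma]$ and the ratio of its endpoints is at most $e^{2\delta}$. The function $\bl$ equals $\sigma$ on $[0,y_0]$, and at most three uncontested blocks $I_j$, $j\ge0$, meet $S(g)$. Therefore
\begin{equation}\label{cover}
\bl(S(g))\hbox{ is covered by }X(g)+4\hbox{ short intervals, and by one if }X(g)=0.
\end{equation}

\section{Uniform local equilibrium}\label{s4}

In this section we prove Theorem \ref{t3}. The required bound is $Cn^2\ell\sigma^7\delta$, so we may assume that $t$ is large and $\ell\le t^{1/3}/\sigma^7$. Let $Z^i$ be the maximizer in \eqref{var} for line $i$, with $s=t$. Put $\lambda^i=\bl(Z^i(0))$ and
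\begin{equation}\label{defm}
m=\hbox{the law of }\lambda=(\lambda^1,\dots,\lambda^n).
\end{equation}

Let $r_k=2^k\ell^3\sigma^6$ for $0\le k\le\kappa$, where $\kappa$ is the largest index with $r_\kappa\le t/\sigma^{15}$. Set
\[
\Psi_k=\Psi_{r_k},\qquad\vep_k=\sigma r_k^{-1/3},\qquad g_k=\sigma^2r_k^{1/3},
\]
\[
R_k=\{p\in[0,t^3]\times[0,t]:r(p)\le r_k\}.
\]
Then $\kappa\le C\log t$, $\ell\sigma\vep_0=1$ and $\delta\le\vep_\kappa\le2\sigma^6\delta$, and Proposition \ref{p8} applies to every $g_k$. We only use $\Psi_k$ at slopes in $[1/(2t),2\sigma]$. There it is a function of $\omega\cap R_k$, Lemma \ref{l6} applies, and Lemma \ref{l7} applies with any $\vep\in[\vep_k,1]$.

\head{Step 1: unstable slopes}
Let $B_k$ be the set of $u\in[1/t,\sigma]$ such that
\[
\Psi_k(ue^{-4\vep_k})\ne\Psi_k(ue^{4\vep_k}),\qquad\hbox{or}\qquad k\ge1\hbox{ and }\Psi_k(u)\ne\Psi_{k-1}(u).
\]
It is a function of $\omega\cap R_k$. Let $J=[u_1,u_2]$ be short. For $k\ge1$, Lemma \ref{l7} with $\vep=\vep_{k-1}\le2\vep_k$ shows that w.h.p.
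\[
\Psi_k(u_1e^{-4\vep_k})\subset\Psi_{k-1}(u_1)\subset\Psi_{k-1}(u_2)\subset\Psi_k(u_2e^{4\vep_k}).
\]
If the two extreme sets are equal, then $B_k$ misses $J$. Lemma \ref{l6} therefore gives, for every $k\ge0$,
\begin{equation}\label{unst}
\P(B_k\cap J\ne\emptyset)\le C\ell\sigma\vep_k.
\end{equation}

\head{Step 2: resampling}
Let $\omega_k$ be obtained from $\omega$ by replacing $\omega\cap R_k$ with an independent copy. It has the law of $\omega$ and is independent of $\omega\cap R_k$. Write $L_k$, $\lambda_k$, $S^i_k$ and $X_k^i$ for $L$, $\lambda$ and the objects $S(g_k)$, $X(g_k)$ of line $i$, all computed in $\omega_k$.

The points of a chain that lie in $R_k$ form an initial segment of it. Let $p$ be the last point of that segment, and replace the segment by a maximal chain of the other environment in the rectangle with corner $p$. By \eqref{u2}, w.h.p.\ this shortens the chain by at most $C\sigma r_k^{1/3}$. Hence w.h.p.
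\[
|L(0;y,t)-L_k(0;y,t)|\le g_k/2\quad\hbox{for all }y\ge0.
\]
It follows that w.h.p.
\begin{equation}\label{inS}
\lambda^i,\lambda^i_k\in\bl(S^i_k),\qquad i=1,\dots,n.
\end{equation}
The sets $S_k^i$ are independent of $B_k$, and $\E X^i_\kappa\le C$ by Proposition \ref{p8}. So \eqref{cover}, \eqref{unst} and \eqref{inS} give
\begin{equation}\label{notB}
\P(\lambda^i\in B_\kappa)\le C\ell\sigma\vep_\kappa\le C\ell\sigma^7\delta.
\end{equation}

\head{Step 3: replacing $\eta_t$ by $\Psi_\kappa(\lambda)$}
Fix a line and drop its index. Call a configuration \emph{crowded} if it has more than $\ell\log t$ particles in $W$. We claim that, outside an event of probability $C\ell\sigma^7\delta$, the configurations $\eta_t\cap W$ and $\Psi_\kappa(\lambda)$ are equal or are both crowded.

We may assume the following four properties.
\begin{itemize}
\item[(a)] $\Phi(y_0,t)$ and $\Psi_\kappa(\sigma)$ are crowded, and $|\Phi(y_0,t)|\le4\ell\sigma$.
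\item[(b)] For all $j\ge-1$ with $y_j\le t^3$, writing $u_j=\sqrt{t/y_j}$,
\[
\Psi_\kappa(u_je^{-2\vep_\kappa})\subset\Phi(y_j,t)\subset\Psi_\kappa(u_je^{2\vep_\kappa}).
\]
\item[(c)] $\Phi(t^3/4,t)$ and $\Psi_\kappa(2/t)$ are empty.
\item[(d)] $X(4\ell\sigma)=0$ and $\lambda\notin B_\kappa$.
\end{itemize}
Indeed, (a) and (b) hold w.h.p.\ by Lemma \ref{l7}; for (a), compare with Poisson processes of rates $\sigma/2$ and $2\sigma$. Property (c) fails with probability $O(\ell/t)$ by Lemma \ref{l6}. Property (d) fails with probability $O(\ell\sigma^7\delta)$ by Proposition \ref{p8} and \eqref{notB}.

If $|\eta_t\cap W|>4\ell\sigma$, then $Z(0)<y_0$ by (a) and Lemma \ref{l5}. So $\lambda=\sigma$ and both configurations are crowded. Otherwise
\[
F_0(Z(\ell))\ge F_\ell(Z(\ell))=h(\ell)\ge h(0)-4\ell\sigma,
\]
so $Z(0)$ and $Z(\ell)$ both belong to $S(4\ell\sigma)$. If this set is contained in $[0,y_0)$, then $\eta_t\cap W\supset\Phi(y_0,t)$ and $\lambda=\sigma$, and again both configurations are crowded.

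In the remaining case, (d) shows that $S(4\ell\sigma)\subset I_j^+$ for some $j\ge0$. By Lemma \ref{l5},
\[
\Phi(y_{j+2},t)\subset\eta_t\cap W\subset\Phi(y_{j-1},t).
\]
If $y_{j+2}>t^3$, both configurations are empty by (c). If $y_{j+2}\le t^3$, then $u_{j-1}$ and $u_{j+2}$ are within a factor $e^{2\delta}$ of $\lambda$. Property (b) now gives
\[
\Psi_\kappa(\lambda e^{-4\vep_\kappa})\subset\eta_t\cap W\subset\Psi_\kappa(\lambda e^{4\vep_\kappa}).
\]
Since $\lambda\notin B_\kappa$, all these sets equal $\Psi_\kappa(\lambda)$. This proves the claim.

For an admissible event $A$ define $G_k(\rho)={\bf1}_A(\Psi_k(\rho^1),\dots,\Psi_k(\rho^n))$. Applying the claim to each line, we get
\begin{equation}\label{e1}
|\P(\eta_t\in A)-\E G_\kappa(\lambda)|\le Cn\ell\sigma^7\delta.
\end{equation}

\head{Step 4: decoupling}
Put $\Delta_0=G_0$ and $\Delta_k=G_k-G_{k-1}$ for $k\ge1$. The random function $\Delta_k$ depends only on $\omega\cap R_k$. The vector $\lambda_k$ is independent of $\omega\cap R_k$ and has law $m$. Therefore
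\[
\E G_\kappa(\lambda)-\int\E G_\kappa(\rho)\,m(d\rho)=\sum_{k=0}^\kappa\E[\Delta_k(\lambda)-\Delta_k(\lambda_k)].
\]
As $|\Delta_k|\le1$, it suffices to bound the probability that $\Delta_k(\lambda)\ne\Delta_k(\lambda_k)$ and \eqref{inS} holds. Condition on $\omega_k$ and let $X_k=\sum_iX_k^i$.

Suppose $X_k=0$. By \eqref{cover}, each $\bl(S_k^i)$ lies in one short interval. The two values of $\Delta_k$ can differ only if $\Psi_k$, or $\Psi_{k-1}$ when $k\ge1$, is not constant on one of these $n$ intervals. By Lemma \ref{l6} this has conditional probability at most $Cn\ell\sigma\delta$.

Suppose $X_k\ge1$ and $k\ge1$. If the two values differ then one of them is nonzero, so $B_k$ meets $\bigcup_i\bl(S^i_k)$. This set is covered by $X_k+4n\le5nX_k$ short intervals. By \eqref{unst} the conditional probability is at most $CnX_k\ell\sigma\vep_k$. The same bound is trivial for $k=0$, because $\ell\sigma\vep_0=1$.

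By Proposition \ref{p8}, $\vep_k\E X_k\le Cn\sigma^2\delta\,g_k\vep_k=Cn\sigma^5\delta$. So each scale contributes at most $Cn^2\ell\sigma^6\delta$, and
\begin{equation}\label{e2}
\Bigl|\E G_\kappa(\lambda)-\int\E G_\kappa(\rho)\,m(d\rho)\Bigr|\le Cn^2\ell\sigma^7\delta.
\end{equation}

\head{Step 5: the queueing measures}
Fix $\rho\in[1/t,\sigma]^n$. Let $\zeta$ be the state at time $t$ of the coupled process governed by $\omega$ with initial law $\pi_\rho$. By \cite[Theorem 1]{FM}, $\zeta$ has law $\pi_\rho$. By Lemma \ref{l7}, w.h.p.\ each $\zeta^i\cap W$ lies between $\Psi_\kappa(\rho^ie^{-\vep_\kappa})$ and $\Psi_\kappa(\rho^ie^{\vep_\kappa})$. Lemma \ref{l6} then gives
\begin{equation}\label{e3}
|\E G_\kappa(\rho)-\pi_\rho(A)|\le Cn\ell\sigma^7\delta.
\end{equation}
Theorem \ref{t3} follows from \eqref{e1}, \eqref{e2} and \eqref{e3}. \qed

\section{Invariant measures and their domains of attraction}\label{s5}

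Write $\|\cdot\|_W$ for the total variation distance between restrictions to $W$. The proof of \eqref{e3} works for every event depending on $W$, and also when some $\rho^i$ vanish. Letting $t\to\infty$ in \eqref{e3} and using Lemma \ref{l6}, we obtain
\[
\|\pi_\rho-\pi_{\rho'}\|_W\le C\ell\sum_i|\rho^i-\rho'^i|,\qquad\rho,\rho'\in[0,\infty)^n.
\]
Hence weak convergence $m_j\to m$ implies $\|\pi_{m_j}-\pi_m\|_W\to0$.

\begin{lemma}\label{l9}
Fix $W$. Let $\mu_j$ be laws at times $t_j\to\infty$, and let $m_j$ be the measures \eqref{defm} averaged over the corresponding initial laws. The numbers of particles in $W$ are tight under $(\mu_j)$ if and only if $(m_j)$ is tight on $[0,\infty)^n$. In that case $\|\mu_j-\pi_{m_j}\|_W\to0$.
\end{lemma}

\head{Proof}
Fix $b$. Theorem \ref{t3} shows that $\mu_j(A)-\pi_{m_j}(A)\to0$, uniformly over events $A$ in $W$ that allow at most $b$ particles per line. The counts are tight under $(\pi_{m_j})$ exactly when $(m_j)$ is tight. Now let $b\to\infty$. \qed

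\head{Proof of Theorem \ref{t1}}
We begin with the last statement. Let $\mu_j\to\mu$ weakly. Then the counts in $(-\ell,\ell]$ are tight. By Lemma \ref{l9}, applied after a translation, a subsequence of $\mu_j$ converges in total variation on this window to some $\pi_{m^{(\ell)}}$. So $\mu$ and $\pi_{m^{(\ell)}}$ agree on $(-\ell,\ell)$. In particular the law under $\pi_{m^{(\ell)}}$ of the counts in $(0,1/2]$ does not depend on $\ell$, so the family $(m^{(\ell)})$ is tight. Any limit point $m$ as $\ell\to\infty$ satisfies $\mu=\pi_m$.

Taking $\mu_j=\mu$ shows that (iii) implies (iv); here $m$ is carried by $(0,\infty)^n$ because $\emptyset\notin\cX$. Condition (iv) implies (i) by \cite[Theorem 1]{FM}, and (i) is (ii) with $v=0$. Finally (ii) implies (iii), since the dynamics commutes with translations. \qed

\head{Proof of Theorem \ref{t2}}
Suppose a line satisfies $N(y)/y\to\rho\in(0,\infty)$. By \eqref{u1}, w.h.p.
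\[
F_0(ut)/t=2\sqrt u-\rho u+o(1)(1+u)\quad\hbox{uniformly in }u\ge0.
\]
Hence $Z(0)/t\to\rho^{-2}$ in probability. If all lines have the stated densities, the measures \eqref{defm} therefore converge to the point mass at $(\rho^1,\dots,\rho^n)$. Lemma \ref{l9} gives convergence in total variation on $W$. The hypothesis is unchanged by translations, so this holds on every bounded interval.

Conversely, suppose the process converges weakly, and consider a line whose limiting density is $\rho$. A mixture of Poisson distributions determines its mixing measure. So Lemma \ref{l9} implies that $\bl(Z(0))\to\rho$ in probability, that is, $Z(0)/t\to\theta:=\rho^{-2}$. For each large $t$, choose a realization in which \eqref{u1} holds and $Z(0)/t$ is close to $\theta$. This gives deterministic numbers $z_t\sim\theta t$ such that
\[
2\sqrt{z_tt}-N(z_t)\ge2\sqrt{yt}-N(y)-o(t)\quad\hbox{uniformly in }0\le y\le t^2.
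\]
Fix $a>1$. Use this inequality at time $t$ with $y=z_{at}$, and at time $at$ with $y=z_t$. We get
\[
2\sqrt\theta(\sqrt a-1)t-o(t)\le N(z_{at})-N(z_t)\le2\sqrt\theta(a-\sqrt a)t+o(t).
\]
Summing over $t=a^j$, we see that every limit point of $N(z_{a^j})/a^j$ lies between $2\sqrt\theta/(\sqrt a+1)$ and $2\sqrt{\theta a}/(\sqrt a+1)$. Since $N$ is monotone and $a$ can be taken arbitrarily close to 1, we conclude that $N(y)/y\to\theta^{-1/2}=\rho$. \qed

\section{Shocks}\label{s6}

We prove Theorem \ref{t4}. We let many characteristics compete on each side of a shock. The maximum over the competitors fluctuates on a scale smaller than $t^{1/3}$, and so does the position of the shock.

Let $\nu=\lfloor t^{1/10}\rfloor$ and
\[
\Gamma_1=\{t(1+i/\nu):1\le i\le\nu\},\qquad\Gamma_2=\{t(8+i/\nu):1\le i\le\nu\}.
\]
Write $L_y=L(0;y,t)$.

\begin{lemma}\label{l10}
For each integer $M\ge3$ there is $C_M\ge1$ with the following property. Let $t$ be large, $w=C_Mt^{1/3}(\log t)^{-1/3}$ and $\Gamma\in\{\Gamma_1,\Gamma_2\}$. There are a nonempty $\Gamma'\subset\Gamma$ and integers $c_y=2\sqrt{yt}+O(t^{1/3}\log t)$, $y\in\Gamma'$, such that
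\[
\P\Bigl(\bigl|\max_{y\in\Gamma'}(L_y-c_y)\bigr|>2w\Bigr)\le2^{1-M}.
\]
\end{lemma}

\head{Proof}
We first approximate the $L_y$ by independent variables. Put $s_0=t^{2/3}$ and consider the disjoint sectors
\[
V_y=\{(x,s):s_0\le s\le t,\ |x/s-y/t|<1/(2\nu)\},\qquad y\in\Gamma.
\]
For $p\in V_y$ of depth $s_0$, add $2r(p)$ to the maximal length of a chain in $V_y$ lying in the rectangle with corners $p$ and $(y,t)$. Let $\tilde L_y$ be the supremum of this sum over $p$. The variables $\tilde L_y$ are independent.

Draw an increasing curve from $(0,0)$ to $(y,t)$ through a maximal chain. Apply \eqref{u2} from both corners of the rectangle. W.h.p.\ every point $(ay,bt)$ of the curve satisfies
\[
\tfrac12(\sqrt a-\sqrt b)^2\le1-\sqrt{ab}-\sqrt{(1-a)(1-b)}\le C\sigma t^{-2/3}.
\]
At depths at least $s_0$ this gives $|a/b-1|\le C\sigma^{1/2}t^{-1/6}$, so that part of the curve lies in $V_y$. Also by \eqref{u2}, $|L(0;p)-2r(p)|\le C\sigma t^{2/9}$ for all $p\in V_y$ of depth $s_0$. Hence w.h.p.
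\[
|L_y-\tilde L_y|\le t^{1/4}\quad\hbox{for all }y\in\Gamma.
\]

Let $Q_y(k)$ be the least integer $z$ with $\P(L_y>z)\le2^{-k}$, and let $k_1=\lfloor(\log_2t)/20\rfloor$. By \eqref{tail}, for $1\le k\le k_1$,
\[
|Q_y(k)-2\sqrt{yt}|\le Ct^{1/3}(\log t)^{2/3}.
\]
Therefore
\[
\sum_{k=M+1}^{k_1-M}\bigl(Q_y(k+M)-Q_y(k-M)\bigr)\le CMt^{1/3}(\log t)^{2/3}.
\]
The sum has at least $c\log t$ terms, all nonnegative. Average over $y$ and $k$, and take $C_M$ large. There is then a $k$ such that $Q_y(k+M)-Q_y(k-M)\le w$ for at least half of the $y\in\Gamma$. Let $\Gamma'$ consist of $2^k$ of these, which is possible since $2^k\le t^{1/20}$. Set $c_y=Q_y(k)$.

By a union bound, the maximum exceeds $w$ with probability at most $2^{-M}$. On the other hand $\P(L_y\ge c_y-w)>2^{M-k}$, so
\[
\P(\tilde L_y\ge c_y-w-t^{1/4})\ge2^{M-k-1}.
\]
By independence, the maximum is below $-2w$ with probability at most $\exp(-2^{M-1})+o(1)\le2^{-M}$. \qed

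\head{Proof of Theorem \ref{t4}}
Let $\theta=\lceil\ell/4\rceil$ and
\[
c_0=\inf_{\ell\ge1}\bigl[\P({\rm Poisson}(0.3\ell)\ge\theta)-\P({\rm Poisson}(0.2\ell)\ge\theta)\bigr]>0.
\]
Fix $M$ with $2^{5-M}\le c_0$. Take $w,\Gamma_1',\Gamma_2'$ and the $c_y$ from Lemma \ref{l10}. Then $\ell\le w$, and $c_y$ is increasing on $\Gamma_1'\cup\Gamma_2'$.

Define $\eta$ as follows. For consecutive elements $y<y'$ of $\Gamma_1'\cup\Gamma_2'$, place $c_{y'}-c_y$ particles in $(y,y+t^{-5}]$. If $y_*$ is the largest element, place particles at $y_*+it^{-5}$ for all $i\ge1$.

With probability $1-O(t^{-3})$, no point of $\omega$ with time at most $t$ has its position in one of the intervals $(y,y+t^{-5}]$. With the same probability, for every $u>0$ at most $t^5u$ such points have their positions in $(y_*,y_*+u]$. On these events \eqref{var} reads, for $x<t$,
\[
h(x)=\hbox{const}+\max\{H_1(x),H_2(x)\},\qquad H_i(x)=\max_{y\in\Gamma_i'}\bigl(L(x;y,t)-c_y\bigr).
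\]

By \eqref{quad}, the decrease of $H_1$ over an interval lies between those of $L(\cdot\,;2t,t)$ and $L(\cdot\,;t,t)$. The decrease of $H_2$ is at most that of $L(\cdot\,;8t,t)$. In particular $H_2-H_1$ is nondecreasing. Apply Lemma \ref{l7} to the window $(-32w,32w]$, with $\vep$ of constant order. W.h.p., in this window:
\begin{itemize}
\item the jumps of $H_1$ contain a Poisson process of rate $0.6$;
\item the jumps of $H_2$ are contained in a Poisson process of rate $0.4$;
\item the jumps of both are contained in a Poisson process of rate $2$.
\end{itemize}
The third property gives the last assertion of the theorem.

By Lemma \ref{l10}, $|H_2(0)-H_1(0)|\le4w$ with probability at least $1-2^{2-M}$. By the first two properties, $H_2-H_1$ increases by at least $5w$ w.h.p.\ on each of $(-30w,0]$ and $(0,30w]$. So with probability at least $1-2^{3-M}$ we have $H_1>H_2$ to the left of $-30w$ and $H_2>H_1$ to the right of $30w$.

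Let $p(x)=\P(|\eta_t\cap(x,x+\ell/2]|\ge\theta)$. Choose multiples of $\ell/2$
\[
x_-\in[-31w,-30w-\ell/2],\qquad x_+\in[30w,30w+\ell/2].
\]
Then $p(x_-)-p(x_+)\ge c_0-2^{4-M}\ge c_0/2$. There are at most $Cw/\ell$ steps of length $\ell/2$ from $x_-$ to $x_+$. Hence $p(x)-p(x+\ell/2)\ge c\ell/w$ for one of them. Translate $\eta$ so that $x=0$.

Let $A_1$ be the event that $W$ contains at most $\ell\log t$ particles, at least $\theta$ of which are in its left half. Define $A_2$ in the same way with the right half. Both events are admissible, and $\pi_m(A_1)=\pi_m(A_2)$ for every $m$. By the comparison with the Poisson process of rate 2, $\eta_t$ is crowded with probability $O(t^{-3})$. Thus
\[
2\,d_{\ell,t}({\rm Law}(\eta_t),\pi_m)\ge\P(\eta_t\in A_1)-\P(\eta_t\in A_2)\ge c\ell/w-O(t^{-3}).
\]
Since $w=C_Mt^{1/3}(\log t)^{-1/3}$ with $M$ fixed, this is the required bound. \qed

\begin{thebibliography}{99}
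\bibitem{AD} D. Aldous and P. Diaconis. Hammersley's interacting particle process and longest increasing subsequences. \emph{Probab. Theory Related Fields} 103 (1995).
\bibitem{ABL} E. Andjel, M. Bramson and T. M. Liggett. Shocks in the asymmetric exclusion process. \emph{Probab. Theory Related Fields} 78 (1988).
\bibitem{BM} C. Bahadoran and T. S. Mountford. Convergence and local equilibrium for the one-dimensional nonzero mean exclusion process. \emph{Probab. Theory Related Fields} 136 (2006).
\bibitem{BDJ} J. Baik, P. Deift and K. Johansson. On the distribution of the length of the longest increasing subsequence of random permutations. \emph{J. Amer. Math. Soc.} 12 (1999).
\bibitem{BCK} Y. Bakhtin, E. Cator and K. Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.} 27 (2014).
\bibitem{BBS} M. Bal\'azs, O. Busani and T. Sepp\"al\"ainen. Local stationarity of exponential last passage percolation. arXiv:2001.03961.
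\bibitem{BSS} R. Basu, V. Sidoravicius and A. Sly. Last passage percolation with a defect line and the solution of the slow bond problem. arXiv:1408.3464.
\bibitem{BF} O. Busani and P. L. Ferrari. Universality of the geodesic tree in last passage percolation. \emph{Ann. Probab.} 50 (2022).
\bibitem{CHH} J. Calvert, A. Hammond and M. Hegde. Brownian structure in the KPZ fixed point. arXiv:1912.00992.
\bibitem{CG} E. Cator and P. Groeneboom. Second class particles and cube root asymptotics for Hammersley's process. \emph{Ann. Probab.} 34 (2006).
\bibitem{CP1} E. Cator and L. P. R. Pimentel. Busemann functions and equilibrium measures in last passage percolation models. \emph{Probab. Theory Related Fields} 154 (2012).
\bibitem{CP2} E. Cator and L. P. R. Pimentel. On the local fluctuations of last-passage percolation models. \emph{Stochastic Process. Appl.} 125 (2015).
\bibitem{CH} I. Corwin and A. Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} 195 (2014).
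\bibitem{CHHM} I. Corwin, A. Hammond, M. Hegde and K. Matetski. Exceptional times when the KPZ fixed point violates Johansson's conjecture on maximizer uniqueness. arXiv:2101.04205.
\bibitem{DSY} S. Das, E. Sorensen and Z. Yang. Invariant measures for half-space geometric LPP: classification and the one force--one solution principle. arXiv:2605.22787.
\bibitem{DS1} A. Dunlap and E. Sorensen. Viscous shock fluctuations in KPZ. arXiv:2406.06502.
\bibitem{DS2} A. Dunlap and E. Sorensen. Invariant measures and shocks in the KPZ fixed point. arXiv:2508.15598.
\bibitem{FM} P. A. Ferrari and J. B. Martin. Multiclass Hammersley-Aldous-Diaconis process and multiclass-customer queues. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45 (2009); arXiv:0707.4202.
\bibitem{FGN} P. L. Ferrari, P. Ghosal and P. Nejjar. Limit law of a second class particle in TASEP with non-random initial condition. arXiv:1710.02323.
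\bibitem{FN} P. L. Ferrari and P. Nejjar. Anomalous shock fluctuations in TASEP and last passage percolation models. \emph{Probab. Theory Related Fields} 161 (2015).
\bibitem{JRS} C. Janjigian, F. Rassoul-Agha and T. Sepp\"al\"ainen. Ergodicity and synchronization of the Kardar-Parisi-Zhang equation. arXiv:2211.06779.
\bibitem{Lig} T. M. Liggett. Coupling the simple exclusion process. \emph{Ann. Probab.} 4 (1976).
\bibitem{LM} M. L\"owe and F. Merkl. Moderate deviations for longest increasing subsequences: the upper tail. \emph{Comm. Pure Appl. Math.} 54 (2001).
\bibitem{LMR} M. L\"owe, F. Merkl and S. Rolles. Moderate deviations for longest increasing subsequences: the lower tail. \emph{J. Theoret. Probab.} 15 (2002).
\bibitem{PS} M. Pr\"ahofer and H. Spohn. Scale invariance of the PNG droplet and the Airy process. \emph{J. Stat. Phys.} 108 (2002).
\bibitem{Sch} C. Schensted. Longest increasing and decreasing subsequences. \emph{Canad. J. Math.} 13 (1961).
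\bibitem{Sep} T. Sepp\"al\"ainen. A microscopic model for the Burgers equation and longest increasing subsequences. \emph{Electron. J. Probab.} 1 (1996).
\end{thebibliography}

\end{document}
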